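# Strong convergence of random unitary representations of surface groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random $SU(n)$-representation of a closed surface group, sampled from the Atiyah–Bott–Goldman measure, almost surely converges strongly to the regular representation. This solves a problem of Magee. The convergence is uniform over all nontrivial irreducible representations of $SU(n)$ of dimension at most $\exp(n^{1/100})$. We also prove Magee's conjectured commutator-length bound for expected traces, and a central limit theorem for traces.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and write
$$\Gamma=\pi_1(\Sigma)=\langle a_1,b_1,\dots,a_g,b_g\mid R\rangle,\qquad R=[a_1,b_1]\cdots[a_g,b_g].$$
The space of conjugacy classes of irreducible homomorphisms $\Gamma\to SU(n)$ has finite volume for the Atiyah–Bott–Goldman symplectic form. Let $\phi_n$ be a random homomorphism whose class is distributed by the normalized volume. Let $\lambda$ be the regular representation of $\Gamma$. Unitary representations $\psi_n$ *converge strongly* if $\|\psi_n(x)\|\to\|\lambda(x)\|$ for every $x\in\mathbb C[\Gamma]$.

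### Previous results

For Haar-random representations of free groups, strong convergence is due to Collins and Male [CM], following Haagerup and Thorbjørnsen. Magee and de la Salle [MS] extended it to representations of the unitary group of quasi-exponential dimension.

For $\Gamma$, Louder and Magee [LM] constructed strongly convergent sequences. Magee, Puder and van Handel [MPvH] proved strong convergence in probability for uniformly random permutation representations.

For $\phi_n$, the best previous results concern traces. Magee [M1, M2] proved that $\mathbb E\operatorname{Tr}\phi_n(\gamma)$ has an asymptotic expansion in $1/n$ and is $O(1)$ for $\gamma\neq1$. Dahlqvist [D] proved that $n^{-1}\operatorname{Tr}\phi_n(\gamma)\to0$ in $L^2$. These results do not exclude outlying eigenvalues.

In [M2, §1.2], Magee raised the problem of strong convergence of $\phi_n$, calling it "probably very hard". He also conjectured there that $\mathbb E\operatorname{Tr}\phi_n(\gamma)=O(n^{1-2\operatorname{cl}(\gamma)})$, where $\operatorname{cl}$ is commutator length in $\Gamma$. We settle both problems.

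### New results

For $x=\sum x_\gamma\otimes\gamma\in M_D(\mathbb C)\otimes\mathbb C[\Gamma]$, put $\psi(x)=\sum x_\gamma\otimes\psi(\gamma)$ and $\|x\|_1=\sum\|x_\gamma\|$. Let $|x|$ be the largest word length in the support of $x$. Fix $c=1/100$, and let $\Pi_n$ be the set of nontrivial irreducible representations of $SU(n)$ of dimension at most $\exp(n^c)$.

**Theorem A.** *Let $n\ge n_0(g)$, $D\le\exp(n^c)$, $|x|\le n^c$ and $\|x\|_1\le1$. With probability at least $1-\exp(-n^c)$,*
$$\|\pi\phi_n(x)\|\le\|\lambda(x)\|+n^{-c}\qquad\text{for all }\pi\in\Pi_n.$$
*Moreover, under any coupling of the $\phi_n$, almost surely, for all $D$ and $x$,*
$$\max_{\pi\in\Pi_n}\big|\,\|\pi\phi_n(x)\|-\|\lambda(x)\|\,\big|\longrightarrow0 .$$
*In particular, $\phi_n$ converges strongly almost surely.*

Every $\gamma\ne1$ is uniquely $\gamma_0^{d(\gamma)}$ with $d(\gamma)\ge1$ and $\gamma_0$ *primitive*, meaning not a proper power.

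**Theorem B.** *(i) Let $\gamma_1,\dots,\gamma_r\in\Gamma$. Let $h_0\le\infty$ be the least genus of a compact connected oriented surface mapping to $\Sigma$ whose $r$ boundary components represent the conjugacy classes of the $\gamma_i$. The joint cumulant has an asymptotic expansion*
$$\kappa\big(\operatorname{Tr}\phi_n(\gamma_1),\dots,\operatorname{Tr}\phi_n(\gamma_r)\big)\sim\sum_{h\ge h_0}c_h\,n^{2-2h-r}.$$
*In particular, $\mathbb E\operatorname{Tr}\phi_n(\gamma)=O(n^{1-2\operatorname{cl}(\gamma)})$ for $\gamma\in[\Gamma,\Gamma]$.*

*(ii) The family $(\operatorname{Tr}\phi_n(\gamma))_{\gamma\ne1}$ converges in moments to a centered Gaussian family $(G_\gamma)$ with $G_{\gamma^{-1}}=\overline{G_\gamma}$. The covariance $\mathbb E\,G_\gamma\overline{G_\delta}$ is $d(\gamma)$ if $\gamma$ and $\delta$ are conjugate, and $0$ otherwise.*

**Corollary C.** *Fix a hyperbolic metric on $\Sigma$. Almost surely, the lowest Laplace eigenvalue on the flat bundle with holonomy $\pi\phi_n$ tends to $1/4$, uniformly in $\pi\in\Pi_n$.*

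For cusped surfaces, whose fundamental groups are free, such spectral gaps were proved by Zargar [Z].

### Method

We start from the idea of Guralnick, Larsen and Manack [GLM]: the weighted AM–GM inequality, applied to Weyl's dimension formula, bounds the Witten zeta function at any $s>0$ uniformly in large rank. It was used in [M1, D] to truncate character sums for a fixed word. Because it works for small $s$, we can give up about half of the decay in the dimension. In return we get a truncation that is uniform in the word (§2).

Mehler's formula then turns the character sum into a sum over connected surfaces (§§4–5). Finally we use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [CGTvH], with rational approximation as in [MPvH]. An amplification argument (§7) takes the place of concentration of measure.

The letter $C$ denotes varying constants. They depend only on $g$, except in §§6–7, where they may depend on everything except $p$ and $n$.

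## 2. Truncating the character sum

### Representations

A *label* is a pair $\theta=(\mu,\nu)$ of partitions, of size $k=|\theta|=|\mu|+|\nu|$. There are at most $4^k$ labels of size $k$. For $n\ge k$, the label defines the irreducible representation of $U(n)$ with highest weight $(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1)$. Its dimension satisfies $d_\theta(n)\le n^k$.

By Koike's formula [K], its character is $\sum_\eta(-1)^{|\eta|}s_{\mu/\eta}(U)s_{\nu/\eta'}(U^{-1})$. In the variables $p_j=\operatorname{Tr}U^j$, the dual Cauchy identity rewrites this as
$$s_\theta=e^{-\Delta}\big(s_\mu(p_1,p_2,\dots)\,s_\nu(p_{-1},p_{-2},\dots)\big),\qquad \Delta=\sum_{j\ge1}j\,\partial_{p_j}\partial_{p_{-j}}.\tag{1}$$
This description by Wick ordering is implicit in work of Gross and Taylor and explicit in [D].

The coefficients of $s_\mu$ in the $p_j$ have $\ell^1$-norm at most $1$, by Frobenius' formula and Cauchy–Schwarz. On the polynomials in question, $\Delta$ has $\ell^1$-norm at most $k^2$, and $\Delta^i=0$ for $i>k/2$. So the coefficients of $s_\theta$ have $\ell^1$-norm at most $(k+1)^k$.

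Define the *size* of the representation of $SU(n)$ with highest weight $\sum m_j\varpi_j$ to be $\sum m_j\min(j,n-j)$. For $k<n/2$, restriction identifies labels of size $k$ with irreducible representations of $SU(n)$ of size $k$.

**Lemma 1.** *(a) For $n\geq C$, we have $\sum_{\theta\in\widehat{SU(n)}}d_\theta^{-1/2}\le2$.*

*(b) A label of size $k\le n$ has $d_\theta(n)\ge\binom nk$. If $1\le K\le n/4$, every irreducible representation of $SU(n)$ of size at least $K$ has dimension at least $\binom nK$.*

*Proof.* Part (a) follows from [GLM, Theorem 2], whose argument we recall. Apply weighted AM–GM to each factor of Weyl's formula. This gives $d_\theta\ge\prod_j(m_j+1)^{v_j}$, where for $j\le n/2$
$$v_j=v_{n-j}=\sum_{1\le i\le j\le l<n}\frac1{l-i+1}\ge j\log(n/j).$$
The sum in (a) is therefore at most $\prod_j\zeta(v_j/2)$, which tends to $1$.

For (b), the highest weight of $\theta$ dominates $(1^{|\mu|},0^{n-k},(-1)^{|\nu|})$, whose Weyl orbit has at least $\binom nk$ elements. This proves the first claim.

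Weyl's formula is increasing in each $m_j$. If $m_j>0$ for some $j$ with $\min(j,n-j)\ge K$, compare with $\varpi_j$. Otherwise, lower the $m_j$ one unit at a time until the size lies in $[K,2K)$, and use the first claim. ∎

### A uniform Fourier bound

Words in $a_i^{\pm1},b_i^{\pm1}$ are nonempty and need not be reduced. A *trace monomial* is a formal product $\prod_i\operatorname{Tr}w_i$, and its length is the total length of the $w_i$. A *trace polynomial* $f$ is a linear combination of trace monomials with coefficients independent of $n$. Its length is the largest length of its monomials, and $\|f\|_1$ is the $\ell^1$-norm of its coefficients. Write $\mathbb E_nf=\mathbb Ef(\phi_n)$.

**Lemma 2.** *If $f$ is a trace monomial of length at most $q$ and $\theta\in\widehat{SU(n)}$, then*
$$\Big|\int_{SU(n)^{2g}}f\,\chi_\theta(R)\Big|\le n^qd_\theta^{-g}.$$

*Proof.* Expand $f$ in matrix entries. There are at most $n^q$ terms $\prod_i\alpha_i(a_i)\beta_i(b_i)$, in which each factor is a matrix coefficient of a unitary representation at unit vectors. Such a term contributes $\operatorname{Tr}(B_1\cdots B_g)$, where each $B_i$ has the form
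$$B=\iint\alpha(a)\beta(b)\,\theta(aba^{-1}b^{-1})\,da\,db .$$
It suffices to show that $B$ has trace norm at most $1/d_\theta$.

Let $W$ be the space of $\theta$. On the Hilbert–Schmidt space $\operatorname{End}W$, define
$$\Phi(X)=\int\alpha(a)\,\theta(a)X\theta(a)^{-1}\,da.$$
Suppose first that $\alpha=\langle\sigma(\cdot)u,v\rangle$ with $\sigma$ irreducible. By Schur orthogonality, $\Phi$ has rank at most one and norm $\|u\|\|v\|/d_\sigma$ on each copy of $\bar\sigma$, and vanishes on the other constituents. The number of copies is $\dim\operatorname{Hom}_{SU(n)}(\bar\sigma\otimes W,W)\le d_\sigma$. So $\Phi$ has trace norm at most $\|u\|\|v\|$. For our $\alpha$, decomposing into irreducibles and applying Cauchy–Schwarz shows that $\Phi$ has trace norm at most $1$.

Write $\Phi(X)=\sum_js_j\operatorname{Tr}(E_j^*X)F_j$, with $s_j\geq 0$, $\sum s_j\le1$ and $\|E_j\|_{HS}=\|F_j\|_{HS}=1$. Then
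$$B=\sum_js_jF_jY_j,\qquad Y_j=\int\beta(b)\operatorname{Tr}(E_j^*\theta(b))\,\theta(b)^{-1}db .$$
Pair $Y_j$ with a matrix of Hilbert–Schmidt norm $1$. Cauchy–Schwarz, Schur orthogonality and $|\beta|\le1$ give $\|Y_j\|_{HS}\le1/d_\theta$. Thus $F_jY_j$ has trace norm at most $1/d_\theta$. ∎

Let $Q_t$ be the heat kernel of $SU(n)$. Sengupta [S] proved that, as $t\downarrow0$, the probability measures on $SU(n)^{2g}$ with density proportional to $Q_t(R)$ converge to the Atiyah–Bott–Goldman measure on continuous conjugation-invariant functions. By Lemmas 1(a) and 2 we may pass to the limit termwise in the character expansion. Since $\int\chi_\theta(R)=d_\theta^{1-2g}$, for $n\geq C$ we get
$$\mathbb E_nf=\frac{\sum_\theta d_\theta\int f\,\chi_\theta(R)}{\sum_\theta d_\theta^{2-2g}}.\tag{2}$$

Let $\langle f\rangle$ be the Haar integral over $U(n)^{2g}$ for large $n$. It is a rational function of $n$ by the Weingarten formula. When $n$ exceeds the length of $f$, it equals the integral over $SU(n)^{2g}$, as one sees by averaging over the centers. Put
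$$A_K(f)=\sum_{|\theta|\le K}d_\theta(n)\,\langle f\,s_\theta(R)\rangle .$$

Let $f$ be a monomial of length at most $q$, and let $n\ge\max(C,(q+4gK)^2)$. Since $\binom nK\ge n^{K/2}$, Lemma 1 bounds the sum of $d_\theta^{-1}$ over sizes greater than $K$ by $2n^{-K/4}$. Using (2), Lemma 2, $A_K(1)\ge1$ and $|\mathbb E_nf|\le n^q$, we obtain
$$\Big|\mathbb E_nf-\frac{A_K(f)}{A_K(1)}\Big|\le4n^{q-K/4}.\tag{3}$$
In particular, $\mathbb E_nf$ has an asymptotic expansion. It is the coefficientwise limit of the Laurent series of $A_K(f)/A_K(1)$ at $n=\infty$.

## 3. Effective expansions

### Haar integrals and surfaces

Place independent Haar unitaries on the edges of an oriented graph. Let $w_1,\dots,w_r$ be closed paths of total length $\ell$. Let $H^+$ and $H^-$ be their sets of forward and backward edge traversals, ordered by path and then by position.

A *diagram* consists of a bijection $\sigma:H^+\to H^-$ and transpositions $(s_1t_1),\dots,(s_mt_m)$ of $H^+$, with $s_i<t_i$ and $t_1\le\dots\le t_m$. The bijection and the transpositions may only join traversals of the same edge. Put $\sigma'=\sigma\circ(s_1t_1)\cdots(s_mt_m)$. Let $v$ be the number of free matrix indices in $\prod\operatorname{Tr}w_i$ after indices at tails of edges are identified by $\sigma$, and those at heads by $\sigma'$.

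The Weingarten formula, with the monotone expansion of the Weingarten function [MN], states that
$$\Big\langle\prod_i\operatorname{Tr}w_i\Big\rangle=\sum_{\text{diagrams}}(-1)^m\,n^{v-|H^+|-m}.\tag{4}$$
There are at most $\ell^\ell(\ell^2/2)^m$ diagrams with $m$ transpositions, and $v\le\ell$. Hence, for complex $n$,
$$\Big|\Big\langle\prod_i\operatorname{Tr}w_i\Big\rangle\Big|\le2|n|^{2\ell}\qquad\text{when }|n|\ge\ell^2.\tag{5}$$

Following Magee and Puder [MP], each diagram defines a surface. Start with one circle for each path. Suppose the edge $e$ carries $L_e$ forward traversals and $m_e$ transpositions. Applying these transpositions successively gives $m_e+1$ matchings, from $\sigma$ to $\sigma'$. Mark $m_e+1$ points along $e$, and join their preimages on the circles by arcs according to these matchings. Fill the resulting cycles with discs. There are $L_e-1$ discs between consecutive marked points, and $v$ discs over vertices.

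The result is an oriented surface mapping to the graph, with boundary $w_1,\dots,w_r$. Its Euler characteristic is
$$v+\sum_e\big(m_e(L_e-1)-(m_e+1)L_e\big)=v-|H^+|-m.$$

Diagrams on disjoint sets of paths merge uniquely, and their weights multiply. So the joint Haar cumulant of several monomials is the part of (4) in which the surface becomes connected once paths in the same monomial are joined.

### The polynomial method

**Proposition 3.** *Let $q\ge2$ and $0\le k\le q$ be integers. Let $f$ have length at most $q$, with $\|f\|_1\le q^q$ and $|\mathbb E_nf|\le n^k$ for all $n\ge q$. Write $n^{-k}\mathbb E_nf\sim\sum_{j\ge0}u_jn^{-j}$. Then $|u_0|\le 1$, and for $m\ge1$,*
$$|u_m|\le\big(C(q+m)^6\big)^m,\qquad\Big|n^{-k}\mathbb E_nf-\sum_{j<m}u_jn^{-j}\Big|\le\Big(\frac{C(q+m)^6}{n}\Big)^m .$$
*The second bound holds at every $n$ for which $|\mathbb E_nf|\le n^k$.*

*Proof.* Replacing $q$ by $q+m$, assume $m\le q$. Take $K=20q$ and an integer $N=Cq^2$ with $N\ge(q+4gK)^2$, large enough for (3).

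Let $|\theta|\le K$. Since $\langle s_\theta(R)\rangle=d_\theta^{1-2g}$, (5) shows that the zeros of the polynomial $d_\theta$ lie in $|n|<N$. By Lemma 1(b), its degree is $|\theta|$ and its leading coefficient is at least $1/|\theta|!$. For $|n|\ge2N$ we therefore have $|d_\theta(n)|\ge(N/K)^{|\theta|}\ge16^{|\theta|}$, and so $|A_K(1)-1|\le1/3$.

Let $F(z)$ be $n^{-k}A_K(f)/A_K(1)$ as a function of $z=1/n$. It has no pole in $0<|z|\le1/(2N)$. By (5) and the bound on the coefficients of $s_\theta$, we have $|F|\le(2N)^{C_1q}$ on $|z|=1/(2N)$, for an integer $C_1=C_1(g)$. By (3),
$$|n^{-k}\mathbb E_nf-F(1/n)|\le n^{-2q}\qquad(n\ge2N).$$
Thus $F$ is holomorphic at $0$, with Taylor coefficients $u_j$ for $j\le q$.

Let $P$ be its Taylor polynomial of degree $J=(C_1+4)q$, and put $N'=4N^2+2J^2$. For integers $n\ge N'$, Cauchy's estimates give $|F(1/n)-P(1/n)|\le n^{-2q}$. Hence
$$|n^{-k}\mathbb E_nf-P(1/n)|\le2n^{-2q},\qquad |P(1/n)|\le2 .$$

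In the supremum norm on $[0,1/N']$, Markov's inequality reads $\|P'\|\le2J^2N'\|P\|$. Each point of this interval is within $1/(2N'^2)$ of some $1/n$ with $n\ge N'$. So $\|P\|\le2+\frac12\|P\|$, that is, $\|P\|\le4$. Iterating Markov's inequality gives $\|P^{(j)}\|\le(Cq^6)^j$ for $j\ge1$.

This bounds the coefficients. Taylor's theorem bounds the remainder for $n\ge N'$. For $n<N'\le Cq^4$, use the triangle inequality and the coefficient bounds. ∎

## 4. The genus expansion: proof of Theorem B(i)

Introduce a formal variable $t$, and set
$$\mathcal K_t(U)=\sum_{\text{labels }\theta}t^{|\theta|}d_\theta(n)\,s_\theta(U).$$

**Lemma 4.** *We have $\mathcal K_t(U)=b(t,n)\,e^{V(U)}$, where $b\in1+t\,\mathbb Q[n][[t]]$ and*
$$V(U)=\sum_{j\ge1}\frac{t^j\,n\,(\operatorname{Tr}U^j+\operatorname{Tr}U^{-j})-t^{2j}\operatorname{Tr}U^j\operatorname{Tr}U^{-j}}{j(1-t^{2j})}.$$

*Proof.* This is a form of Mehler's formula. By (1) and the Cauchy identity,
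$$\sum_\theta t^{|\theta|}s_\theta(p)s_\theta(y)=e^{-\Delta_y-\Delta_p}\exp\sum_{j\ge1}\frac{t^j}{j}(p_jy_j+p_{-j}y_{-j}).$$
The operator $e^{-\Delta_p}$ multiplies the exponential by $\exp(-\sum_jt^{2j}y_jy_{-j}/j)$. For each $j$, now apply the formal Gaussian identity
$$e^{-j\partial_y\partial_{\bar y}}e^{\alpha y+\beta\bar y-ay\bar y}=\frac1{1-ja}\exp\frac{\alpha y+\beta\bar y-ay\bar y-j\alpha\beta}{1-ja},$$
with $a=t^{2j}/j$, $\alpha=t^jp_j/j$ and $\beta=t^jp_{-j}/j$. Finally, set every $y_{\pm j}=n$. ∎

Define
$$\mathcal E_tf=\frac{\langle f\,\mathcal K_t(R)\rangle}{\langle\mathcal K_t(R)\rangle}=\frac{\langle fe^{V(R)}\rangle}{\langle e^{V(R)}\rangle}\in\mathbb C((1/n))[[t]].$$
Although $V$ is singular at $t=1$, this series can be evaluated there. If $f$ has length $q$, Lemmas 1(b) and 2 show that the coefficient of $t^k$ in $\langle f\mathcal K_t(R)\rangle$ is $O(n^{q-k})$. So this numerator lies in the ring
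$$\mathcal R=\mathbb C[[t/n,1/n]][n],$$
and $\langle\mathcal K_t(R)\rangle\in1+(t/n)\mathbb C[[t/n,1/n]]$ is a unit of $\mathcal R$.

In an element of $\mathcal R$, the coefficient of each power of $n$ is a polynomial in $t$. Thus setting $t=1$ is a ring homomorphism $\mathcal R\to\mathbb C((1/n))$. By (3), it sends $\mathcal E_tf$ to the asymptotic expansion of $\mathbb E_nf$. It therefore sends the cumulants $\kappa_t$ of $\mathcal E_t$ to the expansions of the true cumulants.

Choose words $w_i$ representing $\gamma_i$. Differentiating $\log\langle\exp(\sum z_i\operatorname{Tr}w_i+V(R))\rangle$ at $z=0$ gives, as a power series in $t$,
$$\kappa_t(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_r)=\sum_{m\ge0}\frac1{m!}\,\kappa_{\rm Haar}\big(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_r,\underbrace{V(R),\dots,V(R)}_m\big).\tag{6}$$
Expand each $V(R)$ and apply (4). Complete the surface of each diagram as follows.

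- For each inserted term $n\operatorname{Tr}R^{\pm j}$, cap its boundary circle with a disc.
- For each inserted term $\operatorname{Tr}R^j\operatorname{Tr}R^{-j}$, join its two circles by a tube, respecting orientation.

Map the discs and tubes to $\Sigma$ through the $4g$-gon attached along $R$. A disc adds $1$ to the Euler characteristic, which matches its factor $n$. A tube adds $0$.

Each term of (6) is thus a power series in $t$ times $n^{\chi(S)}$, where $S$ is a connected oriented surface mapping to $\Sigma$ with boundary $w_1,\dots,w_r$. Only the powers $n^{2-2h-r}$ with $h\ge h_0$ occur. Setting $t=1$ proves the expansion. For $r=1$ we have $h_0=\operatorname{cl}(\gamma)$. ∎

## 5. The Gaussian limit: proof of Theorem B(ii)

We use three standard facts about $\Gamma$. First, $d(\gamma)\le C|\gamma|$. Second, no nontrivial element is conjugate to its inverse. Third, if $\gamma$ is primitive and $b\gamma^ib^{-1}\in\langle\gamma\rangle$ for some $i\ne0$, then $b\in\langle\gamma\rangle$.

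For nontrivial elements, part (i) shows that the means and all cumulants of order at least $3$ tend to zero. So does $\kappa(\operatorname{Tr}\phi_n(\gamma),\operatorname{Tr}\phi_n(\delta^{-1}))$ when $\gamma$ and $\delta$ are not conjugate. It remains to prove the following: if $w$ represents a primitive element $\gamma$ and $i\ge1$, then the coefficient of $n^0$ in $\kappa_t(\operatorname{Tr}w^i,\operatorname{Tr}w^{-i})$ equals $i$ at $t=1$.

**Step 1: passing to a cover.** Let $\tilde\Sigma$ be the cover with fundamental group $\langle\gamma\rangle$, with the lifted cell structure. Let $\tilde w$ be the closed lift of $w$ at the base point. For a face $z$, let $R_z$ be the lift of $R$ that bounds it.

Place independent Haar unitaries on the edges of $\tilde\Sigma$. For a finite set $Z$ of faces, define $\mathcal E_t^Z$ and $\kappa_t^Z$ as in §4, with the weight $\prod_{z\in Z}\mathcal K_t(R_z)$. Formula (6) holds for them, with $\sum_{z\in Z}V(R_z)$ in place of $V(R)$.

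Fix $K$. We claim that, for all sufficiently large $Z$,
$$[t^Kn^0]\,\kappa_t(\operatorname{Tr}w^i,\operatorname{Tr}w^{-i})=[t^Kn^0]\,\kappa_t^Z(\operatorname{Tr}\tilde w^i,\operatorname{Tr}\tilde w^{-i}).\tag{7}$$
The left side is a finite sum over terms whose completed surface $S$ is an annulus. A term on the right is such a term together with a choice of face for each insertion, subject to the condition that the diagram only joins traversals of the same lifted edge. Equivalently, it is a term on the left together with a lift of $S\to\Sigma$ that has boundary $\tilde w^i,\tilde w^{-i}$ and uses only faces in $Z$. The weights agree.

Since $\pi_1(S)$ is generated by the first boundary circle, there is exactly one lift extending $\tilde w^i$. Its second boundary is a closed lift of $w^{-i}$. By the third fact above, the only such lift is $\tilde w^{-i}$. Once $Z$ contains the finitely many faces used by these lifts, (7) follows.

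**Step 2: computing on the cover.** The dual graph of $\tilde\Sigma$ is infinite, connected and locally finite. Let $Z_m$ be the ball of radius $m$ about a fixed face, together with the finite components of its complement. These finite sets increase and exhaust the faces. Put $Z_{-1}=\emptyset$.

A face $z\in Z_m\setminus Z_{m-1}$ can be joined to the complement of $Z_m$ by a path avoiding $Z_{m-1}$. Choose a shortest such path. Call its next face the *parent* of $z$, and let $e(z)$ be the edge crossed. The parent relation has no cycles, and each $Z_m$ contains the children of its members.

Let $Y$ be the $1$-skeleton with all edges $e(z)$ removed. The path $R_z$ traverses $e(z)$ exactly once. Its other edges lie in $Y$ or are of the form $e(z')$ with $z'$ a child of $z$. We can therefore replace the variable on $e(z)$ by the holonomy $U_z$ of $R_z$, treating children first. By invariance of Haar measure, the $U_z$ for $z\in Z_m$ and the variables on $Y$ are independent Haar unitaries. The holonomy of $\tilde w$ is a fixed word in finitely many of them.

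Let $f(U)$ be a polynomial of degree at most $q$ in the entries of $U$ and $\bar U$. By the Peter–Weyl theorem, only labels of size at most $q$ contribute to $\int f(U)\mathcal K_t(U)\,dU$. This integral is thus a polynomial in $t$, and its value at $t=1$ is $f(I)$. Also $\int\mathcal K_t(U)\,dU=1$.

Consequently, $\kappa_t^{Z_m}(\operatorname{Tr}\tilde w^i,\operatorname{Tr}\tilde w^{-i})$ is a polynomial in $t$, independent of $m$ for large $m$. Its value at $t=1$ is obtained by setting all $U_z=I$.

This substitution replaces each $e(z)$, recursively, by the rest of the boundary of $z$. It defines a retraction $\tilde\Sigma\to Y$ that takes every loop to a homotopic loop. Hence $\pi_1(Y)\cong\mathbb Z$, and $\tilde w$ is sent to a generator. That generator is conjugate to the unique simple cycle of $Y$, whose holonomy $U$ is Haar distributed. The value at $t=1$ is therefore $\mathbb E|\operatorname{Tr}U^i|^2=i$. With (7), this finishes the proof. ∎

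## 6. Two counting estimates

The first estimate below is essentially that of [MPvH]. We use their geometric argument, and the rapid decay reduction of [MS], to prove both.

**Lemma 5.** *Let $x\in M_D(\mathbb C)\otimes\mathbb C[\Gamma]$, $\rho=\|\lambda(x)\|$ and $y_p(\gamma)=\|(x^p)_\gamma\|$. With $\mathcal C$ ranging over nontrivial conjugacy classes,*
$$\limsup_{p\to\infty}\Big(\sum_{d(\gamma)\ge2}y_p(\gamma)\Big)^{1/p}\le\rho,\qquad\limsup_{p\to\infty}\Big(\sum_{\mathcal C}\Big(\sum_{\gamma\in\mathcal C}y_p(\gamma)\Big)^2\Big)^{1/(2p)}\le\rho .$$

*Proof.* The rapid decay property [J] states that $\|\lambda(y)\|\le C(1+|y|)^C\|y\|_2$ for $y\in\mathbb C[\Gamma]$. Also $\|y_m\|_2\le\sqrt D\,\rho^m$. Given $\rho'>\rho$, we can thus fix $m$ with $\|\lambda(y_m)\|\le\rho'^m$. Splitting $x^p$ into blocks of length $m$ gives the pointwise bound
$$y_p\le f_1*\dots*f_s,\qquad s\le p,\qquad\prod_i\|\lambda(f_i)\|\le C\rho'^p,$$
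where the $f_i\ge0$ are supported in a fixed ball.

Let $\Gamma$ act cocompactly on $\mathbb H^2$, with base point $o$. Let $\gamma=\gamma_0^d$ with $\gamma_0$ primitive, and let $z$ be the projection of $o$ to its axis. Choose $b\in\Gamma$ with $bo$ within $C$ of $z$, and set $h=b^{-1}\gamma_0b$. Then $bh^io$ is within $C$ of $\gamma_0^iz$, and the axis of $h$ passes within $C$ of $o$.

The translation length $\ell$ of $\gamma$ is bounded below, and
$$\sinh\tfrac12\operatorname{dist}(o,\gamma o)=\cosh\operatorname{dist}(o,z)\,\sinh\tfrac12\ell .$$
So the broken geodesic $o,z,\gamma z,\gamma o$ has length at most $\operatorname{dist}(o,\gamma o)+C$. Of any three points in order on it, the middle one is therefore within $C$ of the geodesic joining the other two.

A path of length $O(p)$ passes within $C\log p$ of every point of the geodesic between its endpoints [BH, III.H.1.6]. Suppose $d\ge2$, and apply this fact four times in succession. Every walk from $1$ to $\gamma$ counted by $f_1*\dots*f_s$ then passes, in order, within $C\log p$ of $b$, $bh$, $bh^2$ and $bh^d$.

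Let $\beta$ be the indicator of the ball of radius $C\log p$ in $\Gamma$, so that $\|\lambda(\beta)\|\le p^C$. Cut $f_1*\dots*f_s$ into five consecutive, possibly empty, blocks. Convolve each block with $\beta$ on both sides to obtain $F_1,\dots,F_5$. Then
$$y_p(\gamma)\le\sum_{\text{cuts}}F_1(b)F_2(h)F_3(h)F_4(h^{d-2})F_5(b^{-1}).$$
The triple $(b,h,d)$ determines $\gamma$, and $d\le Cp$ on the support of $y_p$. Sum over these triples, using Cauchy–Schwarz in $b$ and in $h$, and $\|F\|_\infty\le\|F\|_2\le\|\lambda(F)\|$. The total is at most $p^C\rho'^p$. This proves the first estimate.

For the second, allow any $d\ge1$ and cut only near $b$ and $bh^d$. With $u=h^d$, this gives $y_p(\gamma)\le\sum_{\rm cuts}F_1(b)F_2(u)F_3(b^{-1})$. A conjugacy class of translation length $O(p)$ has $O(p)$ members whose axes pass within $C$ of $o$. Hence
$$\sum_{\gamma\in\mathcal C}y_p(\gamma)\le\sum_{\rm cuts}\|F_1\|_2\|F_3\|_2\Big(Cp\sum_{u\in\mathcal C}F_2(u)^2\Big)^{1/2}.$$
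Squaring and summing over $\mathcal C$ gives at most $p^C\rho'^{2p}$. ∎

## 7. No outliers at any order

Fix a label $\pi$ of size $k\ge1$ and an integer $L\ge1$. Fix a self-adjoint $x\in M_D(\mathbb C)\otimes\mathbb C[\Gamma]$ with $\|x\|_1\le1$ and $|x|\le L$. Put $\rho=\|\lambda(x)\|\le1$, and $X_n=\pi\phi_n(x)$ for $n\ge\max(k,2)$. Let $\tau$ be the canonical trace on $C_r^*(\Gamma)$. For $h\in C[-1,1]$, define
$$M_n(h)=\frac1{2D}\Big(\operatorname{Tr}h(X_n)-d_\pi(n)\,(\operatorname{Tr}\otimes\tau)\,h(\lambda(x))\Big).$$
Then $|M_n(h)|\le n^k\|h\|_\infty$. For a polynomial $h$,
$$M_n(h)=\frac1{2D}\sum_{\gamma\ne1}\operatorname{Tr}\big(h(x)_\gamma\big)\,s_\pi(\phi_n(\gamma)).\tag{8}$$

Let $T_p$ be the $p$-th Chebyshev polynomial. By (8), $M_n(T_p)$ is a trace polynomial of length at most $kLp$ and $\ell^1$-norm at most $3^p(k+1)^k$. Proposition 3 therefore applies to $\prod_{i=1}^rM_n(T_{p_i})$, with $q=4kL\sum(p_i+1)$ and with $kr$ in place of $k$. It bounds each expansion coefficient, and each remainder constant, polynomially in the $p_i$.

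Chebyshev coefficients of smooth functions decay faster than any polynomial, so we may sum these expansions. This gives distributions $\omega_{r,j}$ on $\mathbb R^r$, supported in $[-1,1]^r$, such that for smooth $h_i$,
$$\mathbb E\prod_{i=1}^rM_n(h_i)\sim\sum_{j\ge-kr}\omega_{r,j}(h_1\otimes\dots\otimes h_r)\,n^{-j}.\tag{9}$$
For $j<0$, (8) and Theorem B show that $\omega_{r,j}$ vanishes on polynomials. So it is zero.

**Proposition 6.** *If $h$ is smooth and vanishes near $[-\rho,\rho]$, then $\omega_{1,j}(h)=0$ for all $j$.*

*Proof.* **Step 1: the Gaussian limit is small.** Let $S_\gamma$ be $s_\pi$ evaluated at $p_j=G_{\gamma^j}$. Put
$$N_p=\frac1{2D}\sum_{\gamma\ne1}\operatorname{Tr}\big((x^p)_\gamma\big)\,S_\gamma .$$
On the support of $x^p$ we have $\|S_\gamma\|_{L^2}\le p^C$.

If $\gamma$ is primitive, the $G_{\gamma^j}$ with $j\ge1$ are independent complex Gaussians of variance $j$. The expectation of a polynomial $P$ in these variables and their conjugates is $(e^\Delta P)(0)$. So (1) gives $\mathbb ES_\gamma=0$, and
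$$|\mathbb EN_p|\le p^C\sum_{d(\gamma)\ge2}y_p(\gamma).$$

The variable $S_\gamma$ depends only on the conjugacy class of $\gamma$. Group the classes by their primitive root, up to conjugacy and inversion. Different groups give independent variables, and each group has $O(p)$ classes meeting the support of $x^p$. Thus
$$\operatorname{Var}N_p\le p^C\sum_{\mathcal C}\Big(\sum_{\gamma\in\mathcal C}y_p(\gamma)\Big)^2 .$$
Since $N_p$ has degree at most $k$ in Gaussian variables, hypercontractivity gives $\|N_p\|_{L^s}\le C_{s,k}\|N_p\|_{L^2}$. By Lemma 5,
$$\limsup_{p\to\infty}\|N_p\|_{L^s}^{1/p}\le\rho\qquad\text{for every }s<\infty.\tag{10}$$

**Step 2: the correction of order $j$ involves at most $3j$ factors.** Fix $j\geq 0$, $r>3j$ and integers $e_1,\dots,e_r\ge0$. Writing $\xi_i$ for the coordinates on $\mathbb R^r$, we claim that
$$\limsup_{p\to\infty}\big|\omega_{r,j}(\xi_1^{p+e_1}\cdots\xi_r^{p+e_r})\big|^{1/p}\le\rho^{r-3j}.\tag{11}$$

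Write each cumulant of traces of nontrivial elements as its Gaussian limit plus a correction $\kappa'$. By Theorem B, a correction with $s$ arguments is $O(n^{-1})$ for $s=1$, $O(n^{-2})$ for $s=2$, and $O(n^{2-s})$ for $s\ge3$. In every case it is $O(n^{-s/3})$. The moment-cumulant formula gives
$$\mathbb E\prod_{a\in A}\operatorname{Tr}\phi_n(\gamma_a)=\sum_{B\subseteq A}m'(B)\;\mathbb E\prod_{a\in A\setminus B}G_{\gamma_a},$$
where $m'(B)$ is the sum, over partitions of $B$, of the products of $\kappa'$ over the blocks.

The coefficient of $n^{-j}$ in $m'(B)$ vanishes unless $|B|\le3j$. If all $|\gamma_a|=O(p)$, this coefficient is $O(p^C)$. Indeed, it is a fixed polynomial in expansion coefficients of moments, and Proposition 3 applies to those.

Expand $\prod_iM_n(\xi^{p+e_i})$ by (8), and apply this formula to each monomial. Group the terms by the set $I\subseteq\{1,\dots,r\}$ of factors that $B$ meets. The quantity $m'(B)$ does not depend on the monomials chosen from the other factors, so summing over those choices reassembles $N_{p+e_i}$. We obtain
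$$\omega_{r,j}\Big(\prod_i\xi_i^{p+e_i}\Big)=\sum_{|I|\le3j}\mathbb E\Big[W_I\prod_{i\notin I}N_{p+e_i}\Big].$$
Here $W_I$ is a polynomial of degree at most $kr$ in Gaussians of variance $O(p)$. Since $\|x\|_1\le1$, its coefficients have $\ell^1$-norm $O(p^C)$. So $\|W_I\|_{L^2}=O(p^C)$. Hölder's inequality and (10) now give (11).

**Step 3: supports.** A compactly supported distribution $\omega$ on $\mathbb R$ is supported in $[-a,a]$, where $a=\limsup_p|\omega(\xi^p)|^{1/p}$ [CGTvH, §4].

Put $Q=\xi_1\cdots\xi_r$. By (11), for every monomial $P$ the pushforward $Q_*(P\omega_{r,j})$ is supported in $[-\rho^{r-3j},\rho^{r-3j}]$. If $\psi$ is smooth and vanishes near this interval, then $(\psi\circ Q)\,\omega_{r,j}$ annihilates every polynomial, and hence is zero. Thus
$$\operatorname{supp}\omega_{r,j}\subseteq\{|\xi_1\cdots\xi_r|\le\rho^{r-3j}\}.\tag{12}$$

**Step 4: amplification.** Fix $\varepsilon>0$ and an integer $J\ge0$. Choose a smooth $h_0\ge0$ that equals $0$ for $|\xi|\le\rho+\varepsilon/2$ and $1$ for $|\xi|\ge\rho+\varepsilon$. Choose $r>3J$ so large that $(\rho+\varepsilon/2)^r>\rho^{r-3J}$.

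By (12), $\omega_{r,j}(h_0^{\otimes r})=0$ for all $j\le J$. Since $2D\,M_n(h_0)=\operatorname{Tr}h_0(X_n)$, (9) gives
$$\mathbb P(\|X_n\|\ge\rho+\varepsilon)\le(2D)^r\,\mathbb E\big[M_n(h_0)^r\big]=O(n^{-J-1}).$$

Now let $h$ be as in the statement. For small $\varepsilon$,
$$|\mathbb EM_n(h)|\le n^k\|h\|_\infty\,\mathbb P(\|X_n\|\ge\rho+\varepsilon).$$
As $J$ was arbitrary, this decays faster than every power of $n$. So every coefficient of its expansion vanishes. ∎

## 8. Proofs of Theorem A and Corollary C

**An explicit tail bound.** Keep the notation of §7. Constants again depend only on $g$. Let $m\ge1$, $0<\varepsilon\le1$ and $s=6m+2$.

Convolve the indicator of $\{\vartheta:|\cos\vartheta|\ge\rho+\varepsilon/2\}$ with $s$ uniform probability densities on $[-\varepsilon/(8s),\varepsilon/(8s)]$, and with one smooth even probability density on $[-\varepsilon/8,\varepsilon/8]$. The result is $h(\cos\vartheta)$, where $h=\sum a_pT_p$ is smooth and $0\le h\le1$. We have $h=0$ for $|\xi|<\rho+\varepsilon/4$, and $h=1$ for $|\xi|\ge\rho+\varepsilon$. Also $|a_p|\le2(8s/(\varepsilon p))^s$ for $p\ge1$, so
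$$\sum_{p\ge0}|a_p|(p+1)^{6m}\le(Cm/\varepsilon)^{8m}.$$

Apply Proposition 3 to $M_n(T_p)$ with $q=4kL(p+1)$, multiply by $a_p$, and sum over $p$. All the expansion terms vanish by Proposition 6. Since $q+m\le5kLm(p+1)$, we get
$$\mathbb P(\|X_n\|\ge\rho+\varepsilon)\le2D\,\mathbb EM_n(h)\le2D\,n^k\Big(\frac{C\,k^6L^6m^{14}}{\varepsilon^8\,n}\Big)^m.\tag{13}$$

**The first assertion of Theorem A.** Replace $x$ by $\frac12\begin{pmatrix}0&x\\x^*&0\end{pmatrix}$. This element is self-adjoint and has $\ell^1$-norm at most $1$. The replacement doubles $D$ and halves the norm in every unitary representation.

For large $n$, Lemma 1(b) shows that every $\pi\in\Pi_n$ comes from a label of size at most $n^c$. There are at most $4^{n^c+1}$ such labels. In (13), take $L=\lfloor n^c\rfloor$, $\varepsilon=n^{-c}/2$ and $m=\lceil4n^c\rceil$. The bracket is at most $Cn^{34c-1}\le n^{-1/2}$. The total failure probability is therefore at most
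$$4^{n^c+2}\,e^{n^c}\,n^{-n^c}\le e^{-n^c}.$$

**The second assertion.** Apply the Borel–Cantelli lemma to the countably many $x$ with entries in $\mathbb Q(i)$, and approximate in $\|\cdot\|_1$. Almost surely, for all $D$ and $x$,
$$\limsup_n\max_{\pi\in\Pi_n}\|\pi\phi_n(x)\|\le\|\lambda(x)\|.$$

On this event, take any $n_i\to\infty$ and any $\pi_i\in\Pi_{n_i}$. The representations $\pi_i\phi_{n_i}$ define a unital $*$-homomorphism
$$C_r^*(\Gamma)\to\prod_iM_{d_{\pi_i}}(\mathbb C)\Big/\bigoplus_iM_{d_{\pi_i}}(\mathbb C).$$
The algebra $C_r^*(\Gamma)$ is simple [H]. So this map is injective, and hence isometric at every matrix level. Thus $\limsup_i\|\pi_i\phi_{n_i}(x)\|=\|\lambda(x)\|$. Since the sequence $(n_i,\pi_i)$ was arbitrary, the convergence is uniform over $\Pi_n$. ∎

**Proof of Corollary C.** We use the standard passage from strong convergence to spectral gaps; compare [LM, Appendix]. Let $F\subset\mathbb H^2$ be a compact fundamental domain. For a unitary representation $\psi$ of $\Gamma$, the time-one heat operator on the associated flat bundle is unitarily equivalent to $\sum_\gamma A_\gamma\otimes\psi(\gamma)$. Here $A_\gamma$ is the operator on $L^2(F)$ whose kernel is the hyperbolic heat kernel at $(u,\gamma v)$.

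Each $A_\gamma$ is compact, and $\sum\|A_\gamma\|<\infty$ by Gaussian decay. So the sum is approximated, uniformly in $\psi$, by finite sums with matrix coefficients. For $\psi=\lambda$ it is the heat operator of $\mathbb H^2$, whose norm is $e^{-1/4}$. Theorem A gives the result. ∎
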